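\documentclass[11pt]{amsart}
\usepackage{amssymb}

\title{Morse-type integrals without the bounded mass property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\vol}{\mathrm{vol}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\PSH}{\mathrm{PSH}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\np}[1]{\langle #1\rangle}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}
\begin{abstract}
We prove new cases of the Ko\l odziej--Tosatti conjecture on Morse-type integrals in nef classes, on manifolds whose Monge--Amp\`ere masses may be unbounded. They include classes containing a positive current with analytic singularities in dimension at most two, and all nef classes on threefolds with $b_2=0$. On every compact complex threefold we also compute the infimum of the Morse-type integrals in an arbitrary class.
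\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a compact connected complex manifold of dimension $n\geq2$, with a Hermitian metric $\omega$, and let $\alpha$ be a smooth closed real $(1,1)$ form. We write $dd^c=\sqrt{-1}\partial\overline\partial$ and $\alpha_u=\alpha+dd^cu$. The Bott--Chern class $[\alpha]$ is \emph{pseudoeffective} if it contains a closed positive current, and \emph{big} if it contains one which dominates a Hermitian metric. It is \emph{nef} if for each $\ve>0$ some smooth $u$ satisfies $\alpha_u\geq-\ve\omega$.

Let $X(\alpha_u,0)$ be the set where $\alpha_u$ is semipositive, and put
$$\M([\alpha])=\inf_{u\in C^\infty(X,\mathbb R)}\int_{X(\alpha_u,0)}\alpha_u^n.$$
Demailly \cite{De10} conjectured that $\M([\alpha])$ is the volume of the class. In Fujiki's class $\mathcal C$ this now follows from the work of Tosatti \cite{To}, see \cite[Corollary 0.5]{LMMQ}. For arbitrary $X$, Ko\l odziej and Tosatti proposed the following.

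\begin{conjecture}[\cite{KT}]\label{con}
If $[\alpha]$ is nef, then $\M([\alpha])=\int_X\alpha^n$.
\end{conjecture}

They proved it when $[\alpha]$ is semipositive, and when some Hermitian metric satisfies $dd^c\omega=0=dd^c(\omega^2)$, so in particular on surfaces. They also obtained the inequality $\M([\alpha])\geq\int_X\alpha^n$ when $n=3$. The condition on the metric was later superseded by the \emph{bounded mass property}
$$\sup\Big\{\int_X(\omega+dd^c\vp)^n\ \Big|\ \vp\in C^\infty(X,\mathbb R),\ \omega+dd^c\vp>0\Big\}<\infty,$$
whose consequences for nef classes and volumes were worked out by Guedj--Lu \cite{GL} and Boucksom--Guedj--Lu \cite{BGL}. However, Xia and Zhang \cite{XZ} have shown that this property fails on a Hopf threefold.

We will only need mass bounds in lower degree, and only above a single potential. Say that a quasi-psh function $V$ has \emph{bounded $p$-mass} if for every $A>0$ the integrals
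$$\int_X(A\omega+dd^c\vp)^j\wedge\omega^{n-j},\qquad 0\leq j\leq p,$$
are uniformly bounded over all bounded $\vp\in\PSH(X,A\omega)$ with $V-A\leq\vp\leq A$. This does not depend on $\omega$, and it is inherited by every quasi-psh function $w\geq V-C$. A class $[\alpha]$ has bounded $p$-mass if some $V\in\PSH(X,\alpha)$ does. Every pseudoeffective class has bounded $1$-mass, so \emph{bounded $(n-2)$-mass is automatic on threefolds}. Further criteria are given in Proposition \ref{crit}.

A closed positive current $T$ has \emph{analytic singularities along} an analytic set $Z$ if there is a modification $\pi:Y\to X$, with $Y$ smooth, such that
\begin{equation}\label{ansing}
\pi^*T=[D]+R.
\end{equation}
Here $D$ is an effective $\mathbb R$-divisor with $\pi(\mathrm{Supp}\,D)\subset Z$, and $R\geq0$ has locally bounded potentials. By Hironaka's theorem this covers potentials of the local form $c\log\sum|f_i|^2+O(1)$.

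\begin{theorem}\label{main}
Conjecture \ref{con} holds for a nef class $[\alpha]$ in each of the following cases.
\begin{itemize}
\item[(a)] $[\alpha]$ contains a closed positive current with analytic singularities along a set of dimension at most $2$.
\item[(b)] $[\alpha]$ has bounded $(n-1)$-mass.
\item[(c)] $n=3$, and the pullback of $[\alpha]$ to some smooth modification contains a current $[D]+R$, where $D$ is an effective $\mathbb R$-divisor and $R\geq0$ has potentials in $W^{1,2}_{\rm loc}$.
\item[(d)] $[\alpha]$ has bounded $(n-2)$-mass, and the de Rham class of $\alpha$ is a limit of classes of smooth closed semipositive $(1,1)$ forms.
\end{itemize}
In particular, on threefolds it holds for every nef class containing an effective $\mathbb R$-divisor, and for all nef classes if $b_2(X)=0$.
\end{theorem}

Case (b) contains the semipositive case and all manifolds with the bounded mass property, hence the whole of \cite[Theorem 1.3]{KT}. It also applies as soon as some $\alpha$-psh function is locally bounded outside a closed set of zero $3$-dimensional Hausdorff measure.

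Our second result does not require nefness. Following Boucksom \cite{Bo}, let
$$\vol([\alpha])=\sup_T\int_XT_{ac}^n,$$
where $T$ runs over the closed positive currents in $[\alpha]$ and $T_{ac}$ is the absolutely continuous part. We set $\vol([\alpha])=0$ if there is no such $T$.

\begin{theorem}\label{volume}
For every class $[\alpha]$ on a compact complex threefold,
$$\M([\alpha])=\vol([\alpha]).$$
The same holds in any dimension if $[\alpha]$ has bounded $(n-2)$-mass. For pseudoeffective $[\alpha]$ the common value is the non-pluripolar mass $\int_X\np{T^n}$ of any closed positive current $T\in[\alpha]$ with minimal singularities.
\end{theorem}

Even the finiteness of $\vol$ is not obvious here. We stress that Conjecture \ref{con} remains open in general, also for $n=3$; Remark \ref{rmk} describes the case that is left. We also do not prove that $\vol([\alpha])>0$ implies bigness, so Theorem \ref{volume} does not settle the version of Demailly's conjecture in which non-big classes are assigned volume zero.

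The main new ingredient is Lemma \ref{cutoff}. The mass of $T^{n-1}$ on the set where the potential exceeds $-t$ may tend to infinity, but it grows like $o(t)$, and this suffices to integrate by parts across the polar set. It yields the monotonicity of non-pluripolar masses, known from \cite{WN} on K\"ahler manifolds and from \cite{BGL} under the bounded mass property. The inequality $\M\leq\vol$ adapts an argument of \cite{To,LMMQ} which goes back to Lamari \cite{La}. For (a) and (c) we use a truncation formula of the type studied in \cite{ABW}, together with Gauduchon metrics on the surfaces in the singular set. A different approach to controlling masses, which we do not use, is that of Popovici \cite{Po}.

\section{Proof of the main results}
From now on $\omega$ is Gauduchon, that is $dd^c(\omega^{n-1})=0$. We normalize $d^c$ so that $du\wedge d^cu=\sqrt{-1}\partial u\wedge\overline\partial u$. Products involving bounded quasi-psh functions are taken in the sense of Bedford--Taylor, expanding multilinearly when non-closed forms occur. We use freely Stokes' formula, the chain rule, the Chern--Levine--Nirenberg inequalities, continuity along decreasing sequences and plurifine locality \cite{BT,DeB}.

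If $T=dd^cv\geq0$ locally, then $\np{T^j}$ is the increasing limit of the currents $\mathbf 1_{\{v>-N\}}(dd^c\max(v,-N))^j$. Its mass may be infinite. When the mass is finite, $\np{T^j}$ is closed \cite[Theorem 1.8]{BEGZ}. We have
\begin{equation}\label{ac}
T_{ac}^n\leq\np{T^n}.
\end{equation}
Indeed, let $\kappa$ be smooth, convex, nondecreasing, constant near $-\infty$, and equal to the identity on $[-N,\infty)$. The standard mollifications $v_\delta$ satisfy $(dd^c\kappa(v_\delta))^n\geq\mathbf 1_{\{v>-N\}}(dd^cv_\delta)^n$, and $dd^cv_\delta\to T_{ac}$ almost everywhere. Now use Fatou's lemma and locality on $\{v>-N\}$.

Next, let $Z\subset X$ be an irreducible surface. On a resolution of $Z$, the pullback of $\omega$ is dominated by a Gauduchon metric. Hence
\begin{equation}\label{surf}
0\leq\int_Z(A\omega+dd^c\vp)\wedge\omega\leq C_ZA\quad\text{for all bounded }\vp\in\PSH(X,A\omega).
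\end{equation}

Finally, we need two forms of Demailly's regularization theorem \cite{De92}. If $\vp$ is quasi-psh and $dd^c\vp$ dominates a smooth form $\gamma$, then there are $\vp_k\downarrow\vp$ with analytic singularities and $dd^c\vp_k\geq\gamma-\ve_k\omega$, where $\ve_k\to0$. If $\vp$ is bounded, the $\vp_k$ can be taken smooth.

\begin{proposition}\label{crit}
A quasi-psh function $V$ has bounded $p$-mass in each of these cases:
\begin{itemize}
\item[(i)] $p\leq1$, or $X$ has the bounded mass property.
\item[(ii)] $V$ is locally bounded outside a closed set $L$ of Hausdorff measure $\mathcal H^{2n-2p+1}(L)=0$.
\item[(iii)] $p=2$ and $V\in W^{1,2}$.
\item[(iv)] $p=2$ and $dd^c(\eta^{n-2})=0$ for some Hermitian metric $\eta$.
\end{itemize}
\end{proposition}
\begin{proof}
(i) For $p\leq 1$ use the Gauduchon condition. In the other case, bound the integrand by $((A+1)\omega+dd^c\vp)^n$ and regularize $\vp$.

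(ii) Fix $1\leq j\leq p$ and coordinates centered at a point $x$, and let $\omega_0$ be the Euclidean form. Choose $q=C|z|^2$ with $dd^cq\geq A\omega$, and put $u=\vp+q$. It suffices to bound $(dd^cu)^j\wedge\omega_0^{n-j}$ near $x$.

By Shiffman's lemma \cite[III.4.7]{DeB}, for almost every unitary splitting $z=(z',z'')\in\mathbb C^j\times\mathbb C^{n-j}$ there is a small $r>0$ such that $\{|z'|=r,\ z''=0\}$ misses $L$. Thus $|u|\leq M$ near $\{r-\delta\leq|z'|\leq r+\delta,\ |z''|\leq\delta\}$, with $M,\delta$ independent of $\vp$. By mollifying we may assume that $u$ is smooth. On each slice $z''=\mathrm{const}$, Stokes' formula shows that $u$ and $\max(u,-M-1)$ have the same Monge--Amp\`ere mass on $\{|z'|<r\}$. The second function is uniformly bounded on $\{|z'|<r+\delta\}$, so this mass is uniformly bounded.

By Fubini's theorem we get a bound for $(dd^cu)^j\wedge\sigma$ near $x$, where $\sigma$ is the Euclidean volume form in $z''$. The form $\omega_0^{n-j}$ is a multiple of the average of $\sigma$ over all splittings, so it lies in the interior of the convex cone which they span. It is therefore a finite positive combination of forms $\sigma$ from the dense family just considered.

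(iii) After subtracting constants we have $V\leq\vp\leq0$. Let $V'=\max(V,\inf\vp)$, so that $V'\leq\vp$ and $\|V'\|_{W^{1,2}}\leq\|V\|_{W^{1,2}}$. Integrating by parts,
\[\begin{split}
\int_Xd\vp\wedge d^c\vp\wedge\omega^{n-1}&=\int_X(-\vp)\,dd^c\vp\wedge\omega^{n-1}\\
&\leq\int_X(-V')(A\omega+dd^c\vp)\wedge\omega^{n-1}\leq C(1+\|d\vp\|_{L^2}).
\end{split}\]
So $\|d\vp\|_{L^2}$ is uniformly bounded, and we conclude by (i) and
$$\int_X(dd^c\vp)^2\wedge\omega^{n-2}=-\int_Xd\vp\wedge d^c\vp\wedge dd^c(\omega^{n-2}).$$

(iv) Use $\eta$ in place of $\omega$. Then $\int_X(dd^c\vp)^2\wedge\eta^{n-2}=0$, and the other terms are bounded by (i).
\end{proof}

For a bounded $(\alpha+\ve\omega)$-psh function $\vp$, with $0<\ve\leq1$, we write
$$m_j=\int_X(\alpha_\vp+\ve\omega)^j\wedge\omega^{n-j}\geq0.$$
Since $\alpha_\vp$ is closed, expanding $((\alpha_\vp+\ve\omega)-\ve\omega)^n$ gives
\begin{equation}\label{expand}
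\int_X\alpha^n=m_n-n\ve\,m_{n-1}+\sum_{k=2}^n\binom nk(-\ve)^km_{n-k}.
\end{equation}
The first assertion below extends the observation made for $n=3$ in \cite[Remark 2.3]{KT}.

\begin{proposition}\label{halves}
If $[\alpha]$ is nef and has bounded $(n-2)$-mass, then
\begin{equation}\label{lower}
\M([\alpha])\geq\int_X\alpha^n.
\end{equation}
Moreover, for any $\alpha$ and any $\vp,\ve$ as above, with $C$ depending only on $n$,
\begin{equation}\label{upper}
\M([\alpha])\leq\int_X\alpha^n+C\ve\sum_{j<n}m_j.
\end{equation}
\end{proposition}
\begin{proof}
For \eqref{lower}, let $\alpha$ be any smooth representative of the class, and let $\vp$ be the largest nonpositive $(\alpha+\ve\omega)$-psh function. For every nef class on a compact Hermitian manifold, $\vp$ is $C^{1,1}$ by \cite{CZ}, and
$$m_n\leq\int_{X(\alpha+\ve\omega,0)}(\alpha+\ve\omega)^n$$
by \cite[proof of Theorem 1.3]{KT}. If $V\leq0$ is $\alpha$-psh with bounded $(n-2)$-mass, then $V\leq\vp\leq0$. So $m_0,\dots,m_{n-2}$ are bounded independently of $\ve$, and \eqref{expand} gives $\int_X\alpha^n\leq m_n+C\ve^2$. Letting $\ve\to0$ yields $\int_X\alpha^n\leq\int_{X(\alpha,0)}\alpha^n$.

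For \eqref{upper}, take smooth $\vp_k\downarrow\vp$ with $\alpha_{\vp_k}+2\ve\omega\geq0$. Then
$$\M([\alpha])\leq\int_X(\alpha_{\vp_k}+2\ve\omega)^n\longrightarrow\sum_{i=0}^n\binom ni\ve^im_{n-i},$$
and we compare with \eqref{expand}.
\end{proof}

We turn to Theorem \ref{volume}. Fix a smooth positive volume form $\mu$ of total mass $1$. For $c>0$, let $\mathcal K_c$ be the set of positive $(1,1)$ currents $S$ such that
$$S\wedge g^{n-1}\geq(c\mu/g^n)^{1/n}g^n\quad\text{for every Hermitian metric }g.$$
This set is convex, weakly closed, and stable under addition of smooth semipositive forms. By the arithmetic-geometric mean inequality it contains every Hermitian metric $\xi$ with $\xi^n\geq c\mu$. Taking absolutely continuous parts and minimizing over a countable dense family of metrics $g$, we see that $S_{ac}^n\geq c\mu$ for $S\in\mathcal K_c$.

\begin{proposition}\label{hb}
On any compact complex manifold, if $c=\M([\alpha])>0$, then $[\alpha]$ contains a current in $\mathcal K_c$. In particular $\M([\alpha])\leq\vol([\alpha])$ for every class.
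\end{proposition}
\begin{proof}
Let $g$ be a Gauduchon metric and $f=(\mu/g^n)^{1/n}$. The linear equation
$$\alpha_u\wedge g^{n-1}=\lambda fg^n,\qquad\lambda=\frac{\int_X\alpha\wedge g^{n-1}}{\int_Xfg^n},$$
has a smooth solution. If $\lambda\leq0$, then $\alpha_u=0$ on $X(\alpha_u,0)$, contradicting $c>0$. So $\lambda>0$, and $\alpha_u^n\leq\lambda^n\mu$ on $X(\alpha_u,0)$, whence $c\leq\lambda^n$. Thus $\xi=c^{1/n}fg\in\mathcal K_c$ satisfies
\begin{equation}\label{xi}
\int_X\xi\wedge g^{n-1}\leq\int_X\alpha\wedge g^{n-1}.
\end{equation}

Let $\mathcal F$ be the space of currents $dd^cU$, with $U$ a real distribution. It is weakly closed by elliptic theory. The functional $S\mapsto\int_XS\wedge\omega^{n-1}$ vanishes on $\mathcal F$ and has weakly compact sublevel sets in $\mathcal K_c$. Hence the convex set $\mathcal K_c+\mathcal F$ is weakly closed.

If it did not contain $\alpha$, the Hahn--Banach theorem would give a smooth real $(n-1,n-1)$ form $\sigma$ with
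$$\int_X\alpha\wedge\sigma<\inf_{S\in\mathcal K_c+\mathcal F}\int_XS\wedge\sigma.$$
Necessarily $dd^c\sigma=0$ and $\sigma\geq0$. The strict inequality survives if we add to $\sigma$ a small positive multiple of $\omega^{n-1}$. The resulting form is $g^{n-1}$ for a Gauduchon metric $g$, which contradicts \eqref{xi}.
\end{proof}

Fix a smooth nondecreasing function $\chi$ on $\mathbb R$ with $\chi=0$ on $(-\infty,-2]$, $\chi'>0$ on $(-2,0]$ and $\chi(0)=1$. Given a quasi-psh function $w\leq0$ and $t\geq1$, write $\chi_t,\chi_t',\chi_t''$ for the values of $\chi,\chi',\chi''$ at $w/t$. These functions vanish outside $\{w>-2t\}$, and $\chi_t\uparrow1$ on $\{w>-\infty\}$.

Expressions containing such a factor are computed after truncating the potentials from below at a sufficiently negative level. By plurifine locality, on $\{w>-2t\}$ the resulting products do not depend on the level, agree with the non-pluripolar ones, and have the usual positivity properties. So the integrations by parts below involve only bounded quasi-psh functions.

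\begin{lemma}\label{cutoff}
Let $\beta$ be a smooth closed real $(1,1)$ form, let $w\leq0$ be a $\beta$-psh function with bounded $(n-2)$-mass, and put $T=\beta_w$. Then, as $t\to\infty$,
\begin{align*}
p_j(t)&:=\int_{\{w>-t\}}T^j\wedge\omega^{n-j}=o(t),\qquad0\leq j\leq n,\\
e(t)&:=\int_{\{w>-t\}}dw\wedge d^cw\wedge T^{n-1}=o(t^2).
\end{align*}
\end{lemma}
\begin{proof}
Choose $A$ with $\beta\leq A\omega$. On $\{w>-t\}$ we have $T^j\leq(A\omega+dd^c\max(w,-t))^j$. So $p_j$ is bounded for $j\leq n-2$. In particular $\np{T^{n-2}}$ has finite mass, and is therefore closed.

Let $\Lambda$ be the primitive of $\chi$ which vanishes near $-\infty$. Then
\begin{equation}\label{chain}
dd^c\big(t\Lambda(w/t)\big)=\chi_t(T-\beta)+t^{-1}\chi_t'\,dw\wedge d^cw.
\end{equation}
Wedge with $T^{n-2}\wedge\omega$, integrate, and drop the nonnegative gradient term:
$$\int_X\chi_tT^{n-1}\wedge\omega\leq Ap_{n-2}(2t)+t\int_X\Lambda(w/t)\,\np{T^{n-2}}\wedge dd^c\omega.$$
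The functions $\Lambda(w/t)$ are uniformly bounded and tend to $\Lambda(0)$ off the polar set of $w$, which $\np{T^{n-2}}$ does not charge. So the last integral tends to
$$\Lambda(0)\int_X\np{T^{n-2}}\wedge dd^c\omega=0.$$
Since $\chi_t\geq\chi(-1)>0$ on $\{w>-t\}$, we get $p_{n-1}(t)=o(t)$.

Now wedge \eqref{chain} with $T^{n-1}$ instead. The left side integrates to zero, so
$$\int_X\chi_tT^n+t^{-1}\int_X\chi_t'\,dw\wedge d^cw\wedge T^{n-1}=\int_X\chi_t\beta\wedge T^{n-1}\leq Ap_{n-1}(2t).$$
Both $\chi$ and $\chi'$ have a positive lower bound on $[-1,0]$, and the remaining estimates follow.
\end{proof}

The next lemma is familiar for big classes. We include a local proof, since here the envelope need not be bounded on any open set.

\begin{lemma}\label{env}
Let $[\alpha]$ be pseudoeffective and let $P$ be the largest nonpositive $\alpha$-psh function. Then $\np{\alpha_P^n}\leq\mathbf 1_{X(\alpha,0)}\alpha^n$.
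\end{lemma}
\begin{proof}
Around a point of the open set $\{P<0\}$, choose a small ball $B$ and a smooth potential $g$ of $\alpha$ such that $v=g+P$ satisfies $\sup_{\overline B}v<\inf_{\overline B}g$. Take continuous functions $f_k\downarrow v$ on $\partial B$ with $f_k<\inf_{\overline B}g$. Let $v_k$ be the continuous psh solution of $(dd^cv_k)^n=0$ in $B$ with boundary values $f_k$.

The $v_k$ decrease to a psh function $\tilde v$ with $v\leq\tilde v<g$, whose upper limit at each point of $\partial B$ is at most $v$. So $\tilde v-g$, extended by $P$ outside $B$, is a nonpositive $\alpha$-psh function. Hence $\tilde v=v$. By locality and continuity along decreasing sequences,
$$(v+N)_+\big(dd^c\max(v,-N)\big)^n=\lim_k\,(v_k+N)_+(dd^cv_k)^n=0$$
for every $N$. Thus $\np{\alpha_P^n}$ is carried by $\{P=0\}$.

Next let $B$ be any coordinate ball, and let $\eta=dd^cq$ be a positive form with constant coefficients such that $\eta\geq\alpha$ on $B$. The psh function $v'=q+\max(P,-1)$ is at most $q$. The standard inequality $(dd^c\max(v',q))^n\geq\mathbf 1_{\{v'\geq q\}}(dd^cv')^n$ gives
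$$\np{\alpha_P^n}=\mathbf 1_{\{P=0\}}\np{\alpha_P^n}\leq\mathbf 1_{\{P=0\}}(dd^cv')^n\leq\eta^n\quad\text{on }B.$$
Shrinking $B$ around a point $x$, we can take $\eta$ arbitrarily close to the positive part of $\alpha(x)$. The top power of this positive part is $\alpha(x)^n$ if $x\in X(\alpha,0)$, and zero otherwise.
\end{proof}

\begin{proof}[Proof of Theorem \ref{volume}]
If $[\alpha]$ is not pseudoeffective, both sides vanish by Proposition \ref{hb}. So by Proposition \ref{crit}(i) we may assume that $[\alpha]$ has bounded $(n-2)$-mass.

We first claim that any two $\alpha$-psh functions $\vp_0,\vp_1\leq0$ with minimal singularities satisfy
\begin{equation}\label{invariance}
\int_X\np{\alpha_{\vp_0}^n}=\int_X\np{\alpha_{\vp_1}^n}.
\end{equation}
The function $h=\vp_1-\vp_0$ is bounded. The function $w=(\vp_0+\vp_1)/2$ has minimal singularities, hence bounded $(n-2)$-mass. Put $T=\alpha_w$ and $\Theta=\sum_{j=0}^{n-1}\alpha_{\vp_0}^j\wedge\alpha_{\vp_1}^{n-1-j}$. On $\{w>-2t\}$ both $\vp_i$ exceed $-4t$, and $0\leq\Theta\leq2^{n-1}T^{n-1}$. Integration by parts gives
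$$\int_X\chi_t\big(\alpha_{\vp_1}^n-\alpha_{\vp_0}^n\big)=\int_Xh\Big(\frac{\chi_t'}t(T-\alpha)+\frac{\chi_t''}{t^2}\,dw\wedge d^cw\Big)\wedge\Theta.$$
The absolute value of the right side is at most
$$C\|h\|_{L^\infty}\Big(\frac{p_n(2t)+p_{n-1}(2t)}t+\frac{e(2t)}{t^2}\Big),$$
which tends to zero by Lemma \ref{cutoff}. Monotone convergence proves \eqref{invariance}.

Now let $\alpha$ be any smooth representative, let $P$ be as in Lemma \ref{env}, and let $v\leq0$ be any $\alpha$-psh function. Both $P$ and $\vp=\max(v,P-N)$ have minimal singularities, and $\vp=v$ on $\{v>-N\}$. Therefore
$$\int_{\{v>-N\}}\np{\alpha_v^n}\leq\int_X\np{\alpha_\vp^n}=\int_X\np{\alpha_P^n}\leq\int_{X(\alpha,0)}\alpha^n.$$
By \eqref{invariance}, the middle integral depends only on the class. Let $N\to\infty$, use \eqref{ac}, and take the infimum over representatives. We obtain
$$\vol([\alpha])\leq\int_X\np{\alpha_P^n}\leq\M([\alpha]),$$
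and Proposition \ref{hb} forces equality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In all four cases $[\alpha]$ has bounded $(n-2)$-mass. In case (a) this follows from Proposition \ref{crit}(ii), because $\mathcal H^5(Z)=0$. By \eqref{lower}, it remains to show that $\M([\alpha])\leq\int_X\alpha^n$. For $0<\ve\leq1$, choose a smooth function $\psi\leq0$, depending on $\ve$, with $\alpha_\psi\geq-\ve\omega$. Constants called $C$ will not depend on $\ve$.

\smallskip
\emph{Case} (b). Let $V\leq0$ be $\alpha$-psh with bounded $(n-1)$-mass. The function $\vp=\max(V,\psi)$ is bounded and $(\alpha+\ve\omega)$-psh, and $m_j\leq C$ for $j<n$. Let $\ve\to0$ in \eqref{upper}. This covers $n=2$, so we now assume $n\geq3$.

\smallskip
\emph{Case} (a). Let $T=\alpha_V$, with $V\leq0$, satisfy \eqref{ansing}. Put $v=V-\psi$ and
$$\vp_N=\max(V,\psi-N)=\psi+\max(v,-N),\qquad N\geq0.$$
These are bounded $(\alpha+\ve\omega)$-psh functions with $V\leq\vp_N\leq0$, so $m_j\leq C$ for $j\leq n-2$. By \eqref{upper}, it suffices to prove that
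\begin{equation}\label{need}
\limsup_{N\to\infty}\int_X\alpha_{\vp_N}^{n-1}\wedge\omega\leq C.
\end{equation}

We work on $Y$, omitting pullbacks, and set $\Xi=\sum_{i=0}^{n-2}R^i\wedge\alpha_\psi^{n-2-i}$. Since $\alpha_{\vp_N}-\alpha_\psi=dd^c(v+N)_+$,
$$\alpha_{\vp_N}^{n-1}-\alpha_\psi^{n-1}=dd^c\Big((v+N)_+\sum_{i=0}^{n-2}\alpha_{\vp_N}^i\wedge\alpha_\psi^{n-2-i}\Big).$$
The factor $(v+N)_+$ vanishes near $\mathrm{Supp}\,D$. Away from $\mathrm{Supp}\,D$, plurifine locality gives $\alpha_{\vp_N}^i=R^i$ on $\{v>-N\}$. So the sum can be replaced by $\Xi$, and as $\Xi$ is closed we find
\begin{equation}\label{trunc}
\alpha_{\vp_N}^{n-1}-\alpha_\psi^{n-1}=dd^c\big(\max(v,-N)\,\Xi\big).
\end{equation}
Because $R$ has bounded potentials, $v$ is integrable with respect to each $R^i$. Hence the right side converges to
$$dd^c(v\,\Xi)=([D]+R-\alpha_\psi)\wedge\Xi=[D]\wedge\Xi+R^{n-1}-\alpha_\psi^{n-1}.$$
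Here $[D]\wedge R^i$ is locally $dd^c(\ell R^i)$, with $\ell$ a potential of $[D]$. It is a closed positive current supported on $\mathrm{Supp}\,D$. With $S_i=\pi_*([D]\wedge R^i)$, we conclude that
$$\lim_{N\to\infty}\int_X\alpha_{\vp_N}^{n-1}\wedge\omega=\int_YR^{n-1}\wedge\pi^*\omega+\sum_{i=0}^{n-2}\int_XS_i\wedge\alpha_\psi^{n-2-i}\wedge\omega.$$

The first term and the term $i=n-2$ do not involve $\psi$. The current $S_i$ is closed and positive, has bidimension $(n-1-i,n-1-i)$, and is supported on $Z$. By the support theorems \cite[III.2]{DeB}, it vanishes for $i<n-3$, while $S_{n-3}=\sum c_l[Z_l]$, where $c_l\geq0$ and the $Z_l$ are the $2$-dimensional components of $Z$. The only remaining term is thus $\sum c_l\int_{Z_l}\alpha_\psi\wedge\omega$, which is at most $C$ by \eqref{surf}. This proves \eqref{need}.

\smallskip
\emph{Case} (c). Pullback by a modification is a bijection between the closed positive currents in the two classes, and it preserves $\int T_{ac}^3$. So by Theorem \ref{volume}, $\M$ is invariant under modifications of threefolds, and we may assume that $[D]+R$ lives on $X$.

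Write $R=\beta+dd^cb$ with $\beta$ smooth, $b\leq0$ and $b\in W^{1,2}$. Demailly's regularization gives $b_\ve$ with analytic singularities such that
$$b\leq b_\ve\leq C,\qquad R_\ve:=\beta+dd^cb_\ve\geq-\ve\omega.$$
A subharmonic function of one variable with finite Dirichlet integral has no logarithmic pole. By slicing, $b$ has zero generic Lelong number along every divisor. Therefore the pole set $Z_\ve$ of $b_\ve$ has dimension at most $1$.

Write $[D]+R_\ve=\alpha_\psi+dd^cv$ and let $\vp_N=\psi+\max(v,-N)$. This function is bounded and $(\alpha+\ve\omega)$-psh, and $m_0,m_1\leq C$ by Proposition \ref{crit}(i). So again we only need \eqref{need}. The proof of \eqref{trunc} applies with $\Xi=R_\ve+\alpha_\psi$, since $(v+N)_+$ vanishes near $\mathrm{Supp}\,D\cup Z_\ve$.

As $Z_\ve$ has codimension at least $2$, \cite[III.4.5 and III.4.9]{DeB} show that $v$ is integrable with respect to $R_\ve$. They also show that $R_\ve^2$ and $[D]\wedge R_\ve$ are well defined and continuous under decreasing approximation of the potentials. Hence
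$$\lim_{N\to\infty}\int_X\alpha_{\vp_N}^2\wedge\omega=\int_XR_\ve^2\wedge\omega+\int_X[D]\wedge(R_\ve+\alpha_\psi)\wedge\omega.$$
To estimate the right side, replace $b_\ve$ by $\max(b_\ve,-M)$ and let $M\to\infty$. These truncations lie between $b$ and $C$, and are $A\omega$-psh for some $A$ independent of $\ve$ and $M$. So the first integral is at most $C$ by Proposition \ref{crit}(iii), and the second by \eqref{surf}.

\smallskip
\emph{Case} (d). Let $\mathcal S\subset H^2(X,\mathbb R)$ be the convex cone of classes of smooth closed semipositive $(1,1)$ forms. Choose such a form $\eta$ whose class lies in the relative interior of $\mathcal S$. For each $\delta>0$ the class of $\alpha+\delta\eta$ belongs to $\mathcal S$, so
$$\alpha+\delta\eta=\alpha_0+d\gamma$$
with $\alpha_0$ a closed semipositive $(1,1)$ form and $\gamma$ a smooth real $1$-form.

Let $w\leq0$ be $\alpha$-psh with minimal singularities, and put $T=\alpha_w+\delta\eta$. Then $T-\alpha_0=d(d^cw+\gamma)$. Completing the square shows that the $(1,1)$ part of $dw\wedge(d^cw+\gamma)$ is at least $-\sqrt{-1}\gamma^{1,0}\wedge\gamma^{0,1}$. Hence, with $\Theta_j=T^j\wedge\alpha_0^{n-1-j}$ and $0\leq j\leq n-1$,
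$$\int_X\chi_t(T-\alpha_0)\wedge\Theta_j=-\frac1t\int_X\chi_t'\,dw\wedge(d^cw+\gamma)\wedge\Theta_j\leq C_\delta\frac{p_j(2t)}t.$$
By Lemma \ref{cutoff} with $\beta=\alpha+\delta\eta$, the right side tends to zero as $t\to\infty$. Summing over $j$, the left sides telescope to $\int_X\chi_t(T^n-\alpha_0^n)$. Together with Theorem \ref{volume}, this gives
$$\M([\alpha])=\int_X\np{\alpha_w^n}\leq\int_X\np{T^n}\leq\int_X\alpha_0^n=\int_X(\alpha+\delta\eta)^n.$$
Let $\delta\to0$.

The last assertion of the theorem follows from (a) and (d).
\end{proof}

\begin{remark}\label{rmk}
On a threefold, Theorem \ref{volume} and \eqref{lower} show that Conjecture \ref{con} is equivalent to the inequality $\int_XT_{ac}^3\leq\int_X\alpha^3$ for closed positive currents $T$ in a nef class $[\alpha]$. We cannot prove this in general. We do not even know whether $\int_X\alpha^3\geq0$ always holds.

Case (c) does restrict a possible counterexample considerably. In a finite-dimensional space, the sum of a convergent series lies in the convex cone generated by its terms. So the divisorial part of a Siu decomposition is cohomologous to a finite effective $\mathbb R$-divisor. Consequently, in a counterexample, on every smooth modification and for every closed positive current in the pulled back class, the potential of the residual part must have infinite Dirichlet integral.
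\end{remark}

\section{An application}
We finish with a consequence for complex Monge--Amp\`ere equations. Let $\mu$ be a smooth positive volume form of total mass $1$. If $[\alpha]$ is nef, then by \cite{TW}, for each $\ve>0$ there are a unique constant $C_\ve>0$ and a smooth function $\vp_\ve$ with
$$\theta_\ve=\alpha+\ve\omega+dd^c\vp_\ve>0,\qquad\theta_\ve^n=C_\ve\mu.$$
It is shown in \cite[Proposition 3.1]{KT} that Conjecture \ref{con} implies $C_\ve\geq\int_X\alpha^n$. We can identify the limit of these constants and solve the limiting equation. The first assertion below extends the Calabi--Yau theorem for pseudoeffective classes of \cite{Bo} to non-K\"ahler threefolds.

\begin{proposition}\label{appl}
Suppose that $[\alpha]$ has bounded $(n-2)$-mass, for example that it is a pseudoeffective class on a threefold. Then there is a closed positive current $T\in[\alpha]$ with
$$\np{T^n}=T_{ac}^n=\M([\alpha])\,\mu.$$
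If $[\alpha]$ is moreover nef, then $C_\ve\geq\M([\alpha])\geq\int_X\alpha^n$ and $C_\ve\to\M([\alpha])$ as $\ve\to0$. In particular, $C_\ve\to\int_X\alpha^n$ in all the cases of Theorem \ref{main}.
\end{proposition}
\begin{proof}
Proposition \ref{hb} gives a closed positive $T\in[\alpha]$ with $T_{ac}^n\geq\M([\alpha])\mu$; if $\M([\alpha])=0$, any closed positive current in the class will do. The proof of Theorem \ref{volume} shows that $\int_X\np{T^n}\leq\M([\alpha])$. With \eqref{ac}, this gives the two equalities.

If $[\alpha]$ is nef, then
$$\M([\alpha])\leq\int_{X(\alpha_{\vp_\ve},0)}\alpha_{\vp_\ve}^n\leq\int_X\theta_\ve^n=C_\ve,$$
and $\M([\alpha])\geq\int_X\alpha^n$ by \eqref{lower}. Suppose that $0<c<\limsup_{\ve\to0}C_\ve$. Along a sequence $\ve\to0$, the metrics $\theta_\ve$ belong to $\mathcal K_c$, and their masses are bounded because $\omega$ is Gauduchon. Any weak limit is a closed positive current in $[\alpha]\cap\mathcal K_c$. Hence $c\leq\vol([\alpha])=\M([\alpha])$.
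\end{proof}

By Proposition \ref{crit}(iv), Theorem \ref{volume} and Proposition \ref{appl} also apply to all pseudoeffective classes on fourfolds which admit a Hermitian metric $\eta$ with $dd^c(\eta^2)=0$.

\end{document}
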